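\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\car}{car}
\DeclareMathOperator{\out}{out}

\title{Extension-Based Proofs Exist Exactly for the Tasks\\ that 2-Set Agreement Cannot Solve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An extension-based proof shows that a distributed task has no wait-free solution by building a bad execution a few steps at a time, as in the valency argument for consensus. Some unsolvable tasks have no such proof, and a criterion was known only for colorless tasks. We show that a finite task, colorless or not, has an extension-based proof if and only if it remains unsolvable when the processes are given \emph{2-set agreement} objects. The proof attaches finite Kripke frames to the task and obtains from them either a valency argument or a simplicial complex that lets an adversary defeat every prover. It follows that the existence of an extension-based proof is decidable, that output queries and assignment queries never help the prover, and that these proofs transfer along all wait-free reductions. For renaming among $n$ processes, they can rule out $n$ names but not $n+1$.
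\end{abstract}

\section{Introduction}

The classical way to prove that a task has no wait-free solution is the valency argument of Fischer, Lynch and Paterson~\cite{FLP}. One finds a configuration whose outcome is undecided, extends it to another such configuration, and repeats. Other impossibility results, notably for set agreement, rest on topology~\cite{HKR}. Alistarh, Aspnes, Ellen, Gelashvili and Zhu~\cite{AAEGZ} formalized arguments of the first kind as \emph{extension-based proofs}, which are winning strategies in a game between a prover and a protocol. They showed that $k$-set agreement has no such proof for $n>k\ge2$. This raises the problem of characterizing the tasks that have one. Shi and Liu~\cite{SL} answered it for colorless tasks, leaving general tasks open.

We solve the problem for all finite tasks. \emph{A task has an extension-based proof if and only if it is not wait-free solvable with registers and 2-set agreement objects} (Theorem~\ref{thm:main}). Thus 2-set agreement, the first example of a task without such a proof, accounts for all the others.

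The argument goes through a finite criterion. We record what a protocol outputs when the processes run one after another, and we organize the possible records into Kripke frames. If no record is consistent, then a valency argument that never runs more than two processes at once refutes every protocol. If some record is consistent, then we turn the frames into a chromatic simplicial complex with connected links. The main work is to show that this weak form of connectivity is enough to defeat every prover, although the complex may have holes of higher dimension.

We use the non-uniform iterated snapshot model, for which the game is studied in~\cite{AAEGZ}. The result also holds in the ordinary single-writer snapshot model. Among its consequences, one can decide whether a task has an extension-based proof, whereas wait-free solvability is undecidable~\cite{GK}.

\paragraph{Related work.}
The idea of defining a protocol lazily, one level at a time, and completing it near the execution chosen by the prover is due to~\cite{AAEGZ}. It was adapted to agreement on a cycle in~\cite{AER}. The closest result to ours is the condition of Shi and Liu~\cite{SL} for colorless tasks, in the immediate snapshot variant of the model. These adversaries let a process copy the output of another, which a task such as renaming forbids. Brusse and Ellen~\cite{BE} added assignment queries to the game and showed that proofs transfer along certain reductions that use one instance of a task. They deduced that several further problems have no extension-based proof. Reductions with several instances are treated in~\cite{SL2} by changing the game. Two different formalizations of valency arguments appear in~\cite{ACR}, where they are shown to fail for set agreement, weak symmetry breaking and $(2n-2)$-renaming, and in~\cite{AFPR}, where they are shown to be complete for one-dimensional colorless tasks.

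Connectivity criteria for tasks go back to~\cite{BMZ}, and disconnected links are used as obstructions for three processes in~\cite{AFPR2}. Our passage from Kripke frames to complexes is a variant of the gluing construction of~\cite{GLR}. The only external result needed for Theorem~\ref{thm:main} is the equivalence between set agreement and bounded concurrency~\cite{GHKR}.

\section{A Kripke frame criterion for tasks}
\label{sec:frames}

This section defines the criterion and translates it into simplicial complexes. The game itself is not needed until Section~\ref{sec:game}.

\paragraph{Complexes and tasks.}
There are $n\ge2$ processes. A \emph{complex} is a family of finite sets, called simplexes, that contains $\emptyset$ and is closed under subsets. It is \emph{chromatic} if each vertex $v$ is colored by a process $\chi(v)$ and the vertices of a simplex have distinct colors. Maximal simplexes are \emph{facets}. A \emph{gallery} is a sequence of facets in which consecutive facets differ in at most one vertex.

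A \emph{task} $\cT=(\cI,\cO,\Delta)$ has finite chromatic complexes $\cI$ and $\cO$, whose vertices are pairs of a process and a value. Every facet of $\cI$ has $n$ vertices. For $\sigma\in\cI$, the subcomplex $\Delta(\sigma)\subseteq\cO$ uses only colors in $\chi(\sigma)$, and $\sigma\subseteq\sigma'$ implies $\Delta(\sigma)\subseteq\Delta(\sigma')$. An \emph{entry} of $\sigma$ is a vertex $x\notin\sigma$ such that $\sigma x:=\sigma\cup\{x\}$ lies in $\cI$. We also write $x$ for the process $\chi(x)$.

\paragraph{Protocols.}
A \emph{snapshot protocol} is a deterministic protocol in which each step updates or scans a single-writer atomic snapshot object. There may be one object or many. A process outputs only after taking a step, and it then terminates. We regard the input of a process as chosen at its first step. The inputs chosen so far must form a simplex $\sigma\in\cI$, the \emph{input} of the configuration. The configuration is \emph{legal} if its outputs form a simplex of $\Delta(\sigma)$.

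A process is \emph{running} if it has taken a step and has not terminated. An execution is \emph{2-concurrent} if at most two processes are running at any time. A protocol \emph{solves $\cT$ 2-concurrently} if its 2-concurrent executions are all finite and reach only legal configurations. A \emph{2-set agreement object} returns to each caller a value already proposed to it, and returns at most two distinct values in all.

\begin{theorem}[{\cite[Sections 2 and 4.1]{GHKR}}]
\label{thm:conc}
A task is solvable 2-concurrently if and only if it is wait-free solvable with registers and 2-set agreement objects.
\end{theorem}

\paragraph{Profiles.}
Suppose that the processes of $\sigma$ have terminated and no other process has started. A profile lists their outputs, together with the outputs obtained when further processes run one after another. The profiles over $\sigma$ form a Kripke frame, that is, a set with one equivalence relation for each process of $\sigma$. Informally, $g\sim_a g'$ says that the processes other than $a$ need not be able to tell $g$ from $g'$.

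\begin{definition}
\label{def:profile}
We define finite sets $G_\sigma$, with equivalence relations $\sim_a$ for $a\in\chi(\sigma)$, by downward induction on $\sigma\in\cI$. For a set $J$ of processes, $\approx_J$ is the equivalence relation generated by the $\sim_a$ with $a\in J$.

A \emph{profile} $g\in G_\sigma$ consists of a simplex $o(g)\in\Delta(\sigma)$ with color set $\chi(\sigma)$ and, for each entry $x$ of $\sigma$, a profile $g_x\in G_{\sigma x}$ with $o(g)\subseteq o(g_x)$. We require that
\begin{equation}
\label{eq:square}
(g_x)_{x'}\approx_{\{x,x'\}}(g_{x'})_x\qquad\text{whenever $x'$ is an entry of $\sigma x$.}
\end{equation}
We put $g\sim_a g'$ if $o(g)$ and $o(g')$ agree outside the color $a$, and $g_x\approx_{\{a,x\}}g'_x$ for every entry $x$ of $\sigma$.
\end{definition}

The criterion is whether $G_\emptyset$ is empty. Directly from the definition,
\begin{equation}
\label{eq:mono}
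g\approx_J g'\quad\text{implies}\quad g_x\approx_{J\cup\{x\}}g'_x .
\end{equation}

\begin{example}
For consensus, let $x$ and $x'$ be two processes with inputs $0$ and $1$. If $g\in G_\emptyset$, then both decide $0$ in $(g_x)_{x'}$ and both decide $1$ in $(g_{x'})_x$. Each relation $\sim_a$ preserves the decision of the other process, and hence the common decision. This contradicts~\eqref{eq:square}, so $G_\emptyset$ is empty.
\end{example}

\paragraph{Normal solutions.}
The simplicial form of the criterion is the following.

\begin{definition}
A \emph{normal solution} of $\cT$ is a chromatic complex $Y$, possibly infinite, with subcomplexes $Y(\sigma)$ for $\sigma\in\cI$ and a color-preserving simplicial map $\out:Y\to\cO$, such that:
\begin{itemize}
\item[(N1)] $\out(Y(\sigma))\subseteq\Delta(\sigma)$, and $\sigma\subseteq\sigma'$ implies $Y(\sigma)\subseteq Y(\sigma')$;
\item[(N2)] every facet of $Y(\sigma)$ has color set $\chi(\sigma)$;
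\item[(N3)] any two facets $y,y'$ of $Y(\sigma)$ are joined by a gallery in $Y(\sigma)$ whose facets all contain $y\cap y'$.
\end{itemize}
\end{definition}

\begin{theorem}
\label{thm:normal}
If $G_\emptyset$ is not empty, then $\cT$ has a normal solution.
\end{theorem}

\begin{proof}
As in~\cite{GLR}, facets will represent states of a Kripke frame. To obtain (N3) we use many facets for each state.

We construct countable complexes $Y(\sigma)$ by induction on $|\sigma|$. The complex $Y(\sigma)$ will consist of the $Y(\sigma')$ for $\sigma'\subsetneq\sigma$, and of simplexes that contain a fresh vertex created for $\sigma$. Hence $Y(\sigma)\cap Y(\sigma')=Y(\sigma\cap\sigma')$. Each facet $y$ of $Y(\sigma)$ will carry a profile $\gamma(y)\in G_\sigma$ with $o(\gamma(y))=\out(y)$, such that
\begin{equation}
\label{eq:P}
\gamma(y)\approx_J\gamma(y')\qquad\text{whenever $y$ and $y'$ agree outside the color set $J$.}
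\end{equation}
Let $Y(\emptyset)=\{\emptyset\}$ and let $\gamma(\emptyset)$ be any element of $G_\emptyset$.

Now let $\sigma\ne\emptyset$. For each $x\in\sigma$ and each facet $y$ of $Y(\sigma\setminus x)$, add to $y$ a fresh vertex of color $x$. Call the resulting facet $y\cdot x$ and give it the profile $\gamma(y)_x$, which determines the output of the fresh vertex.

We check~\eqref{eq:P} for two such facets $y\cdot x$ and $y'\cdot x'$. If $x=x'$, it follows from~\eqref{eq:mono} and the induction hypothesis. If $x\neq x'$, their intersection is $y\cap y'$, which lies in some facet $e$ of $Y(\sigma\setminus\{x,x'\})$. Put $J=\chi(\sigma)\setminus\chi(y\cap y')$, and note that $x,x'\in J$. Apply the induction hypothesis to the pairs $y,\,e\cdot x'$ and $e\cdot x,\,y'$. With~\eqref{eq:square} and~\eqref{eq:mono} this gives
\[
\gamma(y)_x\approx_J(\gamma(e)_{x'})_x\approx_J(\gamma(e)_x)_{x'}\approx_J\gamma(y')_{x'} .
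\]

Next we add a gallery between two facets $y\neq y'$ already constructed for $\sigma$. Let $J$ be the set of colors at which they differ. By~\eqref{eq:P} there is a sequence
\[
\gamma(y)=g_0\sim_{a_1}g_1\sim_{a_2}\cdots\sim_{a_m}g_m=\gamma(y'),\qquad a_i\in J .
\]
By reflexivity, we may pad each end with $|J|$ trivial steps, one for each color in $J$. Put $y_0=y$, and obtain $y_i$ from $y_{i-1}$ by replacing its vertex of color $a_i$. In the last $|J|$ steps use the vertex of $y'$. In all other steps use a fresh vertex, with the output prescribed by $g_i$. Put $\gamma(y_i)=g_i$. Then $y_m=y'$, and every $y_i$ contains $y\cap y'$.

A replaced vertex never returns, so~\eqref{eq:P} holds among the $y_i$. Because of the padding, the old vertices of $y_i$ all lie in $y$ or all lie in $y'$; say they lie in $y$. If an old facet $h$ agrees with $y_i$ outside a set $J'$, then both agree with $y$ outside $J'$. Hence $\gamma(h)\approx_{J'}\gamma(y)\approx_{J'}\gamma(y_i)$, and~\eqref{eq:P} is preserved.

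Repeat this countably many times, so that every pair of facets that ever appears is treated. The union $Y(\sigma)$ satisfies (N1)--(N3).
\end{proof}

A normal solution yields an algorithm. It combines the propose-and-check loop used for renaming~\cite{ABDPR} with convergence inside a link, as in~\cite{BG}.

\begin{proposition}
\label{prop:alg}
A task with a normal solution is solvable 2-concurrently.
\end{proposition}

\begin{proof}
We use one snapshot object. Process $a$ repeatedly writes its input and its \emph{proposal}, a vertex of $Y$ of color $a$ (initially there is none), and then scans. When it \emph{accepts} its proposal $u$, it takes one last step, in which it flags $u$ and outputs $\out(u)$.

After a scan, let $\sigma$ be the set of inputs seen and $\rho$ the set of flagged proposals. Let $L=\{\tau\mid \tau\cap\rho=\emptyset,\ \tau\cup\rho\in Y(\sigma)\}$ be the link of $\rho$. By 2-concurrency, at most one other process $b$ of $\sigma$ is unflagged. We show below that $\rho\in Y(\sigma)$. So $L$ has a vertex of color $a$, and if $b$ exists then $L$ is a connected graph, by (N2) and (N3). In that case fix a spanning tree of $L$ and a root edge, depending only on $\sigma$ and $\rho$. The \emph{parent} of a vertex is its next vertex toward the root edge, and the two ends of the root edge are parents of each other.

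Let $v$ be the proposal of $b$ if it is a vertex of $L$, and otherwise leave $v$ undefined. Process $a$ accepts its proposal $u$ if $u$ is a vertex of $L$ and either $v$ is undefined or $\{u,v\}\in L$. Otherwise it proposes the parent of $v$, or any vertex of $L$ of color $a$ if $v$ is undefined.

We claim that the accepted proposals always form a simplex of $Y(\sigma)$, where $\sigma$ is the current input. When $a$ accepts, the proposals accepted earlier are those of $\rho$, possibly with that of $b$. In the latter case the proposal of $b$ is a vertex of $L$ by induction, so $a$ has tested against it. This proves the claim, and legality follows from (N1).

In an infinite 2-concurrent execution, $\sigma$ and $\rho$ are eventually constant. If only one process keeps taking steps, its next new proposal is accepted. If two do, then eventually all their proposals lie in $L$, and each new one is the parent of a proposal of the other process. Consider the largest distance to the root edge among the proposals written or about to be written. Unless it is zero, it drops once both processes have written twice more. When it is zero, the proposals form the root edge and are accepted. Both cases are contradictions.
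\end{proof}

\section{Iterated protocols via simplicial complexes}
\label{sec:moves}

We fix a normal solution $Y$ and describe the operations with which the adversary will build its protocol.

\subsection{Basic notions}

In the \emph{non-uniform iterated snapshot} (NIS) model there are snapshot objects $S_1,S_2,\dots$. The states of \emph{level} $0$ are the vertices of $\cI$. A process $a$ in a state of level $t$ writes that state to $S_{t+1}$ and then scans $S_{t+1}$. Its new state, of level $t+1$, is $(a,\alpha)$, where the \emph{view} $\alpha$ is the set of states that it saw. A protocol is a map $\delta$ that declares each state of positive level either \emph{active} or \emph{terminated} with some output. States of level $0$ are active. An NIS protocol can be run step for step on a single snapshot object, by appending values and ignoring those of other levels.

Let $K_t$ be the complex whose vertices are the active states of level $t$ and the terminated states of level at most $t$. Its simplexes are the sets of such states that occur in one execution. Thus $K_0=\cI$. The views of one object are nested, and any nested views can be scheduled (compare~\cite[Lemmas 4.5 and 4.6]{AAEGZ}). So the simplexes of $K_{t+1}$ are the sets
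\[
\tau\cup\{(a_1,\alpha_1),\dots,(a_k,\alpha_k)\},
\]
where $\tau$ consists of terminated vertices of $K_t$, the sets $\alpha_1\subseteq\dots\subseteq\alpha_k$ consist of active vertices, $\tau\cup\alpha_k\in K_t$, and the $a_i\in\chi(\alpha_i)$ are distinct. An \emph{active simplex} is a nonempty simplex of active vertices.

For a state $u$ of level at least $t$, let $H_t(u)$ be the set of states of level $t$ that $u$ has \emph{heard}. This is $\{u\}$ if $u$ has level $t$, and otherwise the union of the $H_t(u')$ over the view of $u$. For a set $\beta$ of states, $H_t(\beta)$ is the union of the $H_t(u)$. If $\beta$ is an active simplex, so is $H_t(\beta)$. The \emph{carrier} of $\beta$ is $\car\beta=H_0(\beta)$. Induction on the description above shows that, for a terminated vertex $w$ of $K_t$ and an active simplex $\beta$ of $K_s$ with $s\ge t$,
\begin{equation}
\label{eq:old}
\beta\cup\{w\}\in K_s\iff H_t(\beta)\cup\{w\}\in K_t .
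\end{equation}

\subsection{Three ways to extend a protocol}

The map $\delta$ will be defined one level at a time. Each terminated state $w$ receives a \emph{label} $\lambda(w)$, a vertex of $Y$ of the same color, and it outputs $\out(\lambda(w))$. For an active simplex $\alpha$ of $K_t$, put
\[
\theta(\alpha)=\{\lambda(w)\mid w\text{ is terminated and }\alpha\cup\{w\}\in K_t\}.
\]
This set shrinks as $\alpha$ grows. By~\eqref{eq:old}, for $\beta$ of a later level, $\theta(\beta)$ consists of $\theta(H_t(\beta))$ and possibly some labels of states of level greater than $t$.

\begin{definition}
Suppose that $\delta$ is defined up to level $t$. A \emph{move} at level $t$ is a set $W$ of active vertices of $K_t$ with a color-preserving map $\mu$ from $W$ to the vertices of $Y$, such that
\begin{equation}
\label{eq:move}
\theta(\beta)\cup\mu(\beta)\in Y(\car\beta)\qquad\text{for every active simplex }\beta\subseteq W .
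\end{equation}
It defines level $t+1$ as follows. A state $(a,\beta)$ is terminated if and only if $\beta\subseteq W$, and its label is then the vertex of color $a$ in $\mu(\beta)$. The move is \emph{idle} if $W=\emptyset$.
\end{definition}

A process therefore terminates only when its whole view lies in $W$. Since the views of adjacent states are nested, at level $t+1$ we have:
\begin{equation}
\label{eq:new}
\text{if an active $(a,\alpha)$ is adjacent to a terminated $(b,\beta)$, then $\beta\subseteq\alpha$.}
\end{equation}

\begin{lemma}
\label{lem:safe}
After any sequence of moves, $\theta(\alpha)\in Y(\car\alpha)$ for every active simplex $\alpha$, and every configuration within the defined levels is legal.
\end{lemma}

\begin{proof}
Both claims hold at level $0$. Consider a move at level $t$. It suffices to prove the first claim for a single active vertex $u=(a,\alpha)$. Put $\beta=\alpha\cap W$. By~\eqref{eq:old} and~\eqref{eq:new}, $\theta(u)\subseteq\theta(\alpha)\cup\mu(\beta)$. If $\beta$ is empty, use the induction hypothesis. Otherwise $\theta(u)\subseteq\theta(\beta)\cup\mu(\beta)$, which lies in $Y(\car\beta)\subseteq Y(\car u)$.

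Now take an execution in which some state of level $t+1$ is terminated, and let $\beta$ be the largest view of such a state. All labels in the execution lie in $\theta(\beta)\cup\mu(\beta)$, and its input contains $\car\beta$. Legality follows from~\eqref{eq:move} and (N1).
\end{proof}

\paragraph{Plantings.}
Besides idle moves we use two operations. Let $z$ be an active vertex of level $s$, and let $y$ be a facet of $Y(\car z)$ containing $\theta(z)$. Such a facet exists by Lemma~\ref{lem:safe}. A \emph{planting of $y$ at $z$} starts at level $s$ and consists of zero or more idle moves followed by one move $(W,\mu)$. Every vertex of $W$ must have heard $z$ and have carrier $\car z$, and $\mu$ sends it to the vertex of $y$ of its color. Condition~\eqref{eq:move} holds because $\theta(\beta)\subseteq\theta(z)\subseteq y$ for $\beta\subseteq W$.

\paragraph{Closings.}
Let $v$ be a state of level $c$, where levels $c-1$ and $c$ were defined by idle moves. Let $N(v)$ be the set of states of level $c$ that are equal or adjacent to $v$. The states in the view of $v$ have nested views. Choose a state $z$ in the smallest of these, and call it the \emph{anchor} of $v$. It is active and has level $c-2$. The view of each $u\in N(v)$ meets the view of $v$, so every $u\in N(v)$ has heard $z$. For $s\ge c$, put
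\[
D_s(v)=\{u\text{ active of level }s\mid H_c(u)\subseteq N(v)\text{ and }\car u=\car z\}.
\]

\begin{lemma}
\label{lem:progress}
\textup{(a)} If $u\in D_{s'}(v)$ and $c\le s\le s'$, then $H_s(u)\subseteq D_s(v)$.

\textup{(b)} Suppose that the move at level $s$ has $W\supseteq D_s(v)$. In every execution containing $v$, every active state of level greater than $s$ has a carrier strictly containing $\car z$.
\end{lemma}

\begin{proof}
(a) If $u'\in H_s(u)$, then $H_c(u')\subseteq N(v)$, so $u'$ has heard $z$. Thus $\car z\subseteq\car u'\subseteq\car u=\car z$.

(b) A state $u$ of level $s+1$ in the execution has $H_c(u)\subseteq N(v)$, so $\car u\supseteq\car z$. If equality holds, the argument for (a) puts its view inside $D_s(v)$, and $u$ is terminated. Every later state has heard an active state of level $s+1$.
\end{proof}

The next lemma is the central one. Whatever has been planted near $v$, the adversary can still make a move as in Lemma~\ref{lem:progress}(b). We call this \emph{closing around $v$}.

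\begin{lemma}
\label{lem:close}
Suppose that the moves from level $c$ up to the current level $t$ form a sequence of idle moves and plantings. Then, for some $m$, after $m$ further idle moves there is a move with $W=D_{t+m}(v)$.
\end{lemma}

\begin{proof}
Write $D_s=D_s(v)$ and $\sigma=\car z$. A \emph{chart} at level $s$ consists of a finite tree $R$, a map $f$ from its nodes to facets of $Y(\sigma)$, and a map $\phi$ from $D_s$ to its nodes, such that:
\begin{itemize}
\item the facets of adjacent nodes differ in at most one vertex;
\item for each active simplex $\beta\subseteq D_s$, we have $\theta(\beta)\subseteq f(r)$ for every node $r$ of the subtree spanned by $\phi(\beta)$.
\end{itemize}
At level $c$ there is a chart with one node, mapped to a facet containing $\theta(z)$. We carry it forward across an idle move or a planting, from level $s$ to level $s'$. For $u\in D_{s'}$, let $u^-$ be the state of level $s$ of the same process. It lies in $D_s$ by Lemma~\ref{lem:progress}(a).

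For an idle move, put $\phi'(u)=\phi(u^-)$. This is a chart because $\theta(\beta)=\theta(H_s(\beta))$ and $\phi'(\beta)\subseteq\phi(H_s(\beta))$.

Consider a planting of $y$ at $z'$. By~\eqref{eq:new}, an active vertex adjacent to a newly terminated one has heard $z'$. If $z'\notin D_s$, then no vertex of $D_{s'}$ has heard $z'$, and we proceed as for an idle move. If $z'\in D_s$, then $y$ and $f(\phi(z'))$ are facets of $Y(\sigma)$ containing $\theta(z')$. By (N3) they are joined by a gallery of facets containing $\theta(z')$. Attach this gallery to $R$ as a new path from $\phi(z')$ to a new leaf $e$, with $f(e)=y$. Put $\phi'(u)=e$ if $u$ has heard $z'$, and $\phi'(u)=\phi(u^-)$ otherwise.

Let $\beta\subseteq D_{s'}$ be an active simplex. If all its vertices have heard $z'$, then $\phi'(\beta)=\{e\}$ and $\theta(\beta)\subseteq\theta(z')\cup y=y$. Otherwise $\theta(\beta)=\theta(H_s(\beta))$. The subtree spanned by $\phi'(\beta)$ then lies in the one spanned by $\phi(H_s(\beta))$, together with the new path in case $z'\in H_s(\beta)$. In that case the facets on the new path contain $\theta(z')\supseteq\theta(H_s(\beta))$. So $\phi'$ is a chart, and by induction there is a chart $(R,f,\phi)$ at level $t$.

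We now use idle moves to run approximate agreement on $R$, by the usual rule of moving to a center (see, e.g.,~\cite{NR}). Regard $R$ as a metric tree with unit edges. Put $p(u)=\phi(u)$ on $D_t$. For $(a,\alpha)\in D_{s+1}$ with $s\ge t$, let $p(a,\alpha)$ be the midpoint of a longest path in the convex hull of $p(\alpha)$. This point is within half the diameter of every point of the hull. Adjacent states have nested hulls, so the largest distance between the points of adjacent states is at least halved at each level. Choose $m$ so that it is less than $1$ on $D_{t+m}$.

For $u\in D_{t+m}$, let $\psi(u)$ be a node nearest to $p(u)$. It lies in the subtree spanned by $\phi(H_t(u))$, so $\theta(u)=\theta(H_t(u))\subseteq f(\psi(u))$. Let $\mu(u)$ be the vertex of $f(\psi(u))$ of color $\chi(u)$.

Let $\beta\subseteq D_{t+m}$ be an active simplex. The nodes in $\psi(\beta)$ are pairwise at distance less than $2$, so they are one node or two adjacent nodes. Their facets therefore agree outside some color $a$. Let $u$ be the vertex of $\beta$ of color $a$, or any vertex of $\beta$ if there is none. Then $\theta(\beta)\cup\mu(\beta)\subseteq f(\psi(u))$, which proves~\eqref{eq:move}.
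\end{proof}

\section{A characterization of extension-based proofs}
\label{sec:game}

\subsection{The game}

We recall the game of~\cite[Section 3]{AAEGZ}. A prover questions an unknown protocol in phases. It holds a \emph{committed} execution, initially empty. At the start of a phase, the only \emph{reached} configuration is the one at the end of that execution. For a reached configuration $C$, it may ask two kinds of query.
\begin{itemize}
\item A \emph{step query} names a process $a$ that has not terminated. The answer is the configuration $Ca$ after one step of $a$, which becomes reached. A \emph{chain} is a sequence of step queries, each starting from the answer to the previous one.
\item An \emph{output query} names a set $Q$ of processes and a set $\Pi$ of partial output assignments. The answer is a schedule from $C$, with steps by $Q$ only, after which the outputs form a member of $\Pi$. If there is no such schedule, the answer is \textsc{none}.
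\end{itemize}
After finitely many chains and output queries, the prover must commit to a proper extension that it has reached, and a new phase starts. The prover wins if it reaches an illegal configuration, asks an infinite chain, or plays infinitely many phases. Otherwise it loses. An \emph{extension-based proof} for $\cT$ is a prover that wins against every protocol of the model.

In~\cite{AAEGZ} the prover keeps one configuration for each choice of inputs of the processes that have not started. This is equivalent to choosing an input at the first step, since changing such an input costs one finite chain. Our output queries include those of~\cite{AAEGZ}, which ask whether some process of $Q$ can output a given value. They also include the assignment queries of~\cite{BE}, which prescribe several outputs.

\begin{theorem}
\label{thm:main}
For every task $\cT$, the following are equivalent.
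\begin{enumerate}
\item[\textup{(i)}] $\cT$ has an extension-based proof in the NIS model.
\item[\textup{(ii)}] Some prover that asks only step queries wins against every snapshot protocol.
\item[\textup{(iii)}] $\cT$ is not wait-free solvable with registers and 2-set agreement objects.
\item[\textup{(iv)}] $\cT$ has no normal solution.
\item[\textup{(v)}] $G_\emptyset$ is empty.
\end{enumerate}
\end{theorem}

\begin{proof}
Proposition~\ref{prop:prover} below, with Theorem~\ref{thm:conc}, shows that (v) implies (ii) and (iii). Clearly (ii) implies (i). Proposition~\ref{prop:adv} below shows that (i) implies (iv). Proposition~\ref{prop:alg} and Theorem~\ref{thm:conc} show that (iii) implies (iv). Finally, (iv) implies (v) by Theorem~\ref{thm:normal}.
\end{proof}

Since NIS protocols run step for step on one snapshot object, having an extension-based proof in the single-object model is also equivalent to these conditions.

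\subsection{The prover}

The prover follows~\cite{FLP}, with classes of profiles in place of decision values. Fix a snapshot protocol. All executions in this subsection are 2-concurrent, and a process that has not started is always named together with its input.

Write $Ca^*$ for the configuration reached when $a$ runs alone from $C$ until it terminates, with $Ca^*=C$ if it has already terminated. A \emph{solo extension} of $C$ is a configuration $Ca_1^*\cdots a_k^*$, with $k\ge0$, reached 2-concurrently. There are finitely many. If no process is running in $D$, define $\pi(D)$ recursively: $o(\pi(D))$ is the set of outputs in $D$, and $\pi(D)_x=\pi(Dx^*)$. This object may fail to be a profile.

Call $C$ \emph{bivalent} for two processes $a,b$ if no other process is running in $C$, and $\pi(Ca^*b^*)$ and $\pi(Cb^*a^*)$ are profiles not related by $\approx_{\{a,b\}}$. Then neither $a$ nor $b$ has terminated. Call $C$ \emph{calm} if all the runs defining its solo extensions terminate, and all its solo extensions are legal and not bivalent. Solo extensions of a calm configuration are calm.

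\begin{lemma}
\label{lem:flp}
\textup{(a)} If $D$ is calm, has input $\sigma$ and has no running process, then $\pi(D)\in G_\sigma$.

\textup{(b)} Let $E$ and $E'$ be calm, with the same input $\sigma$. Suppose that they differ at most in the local state of $a\in\chi(\sigma)$, and that no other process is running. Then $\pi(Ea^*)\sim_a\pi(E'a^*)$.

\textup{(c)} If $C$ is bivalent for $a,b$, then one of $Ca$, $Cb$, $Cab$, $Cba$ is not calm.
\end{lemma}

\begin{proof}
(a) Use downward induction on $\sigma$. Each $\pi(Dx^*)$ is a profile, $D$ is legal, and~\eqref{eq:square} holds because $D$ is not bivalent for $x,x'$.

(b) Use downward induction again. Both sides are profiles by (a), and their outputs agree outside $a$. For an entry $x$ of $\sigma$, the configurations $Ex^*$ and $E'x^*$ differ at most in the state of $a$. Neither $E$ nor $E'$ is bivalent for $a,x$, so
\[
\pi(Ea^*x^*)\approx_{\{a,x\}}\pi(Ex^*a^*)\sim_a\pi(E'x^*a^*)\approx_{\{a,x\}}\pi(E'a^*x^*).
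\]

(c) Two steps commute unless one scans an object that the other updates. So, up to exchanging $a$ and $b$, the configurations $Cab$ and $Cba$ differ at most in the state of $a$. Suppose that all four configurations are calm. Apply (b) to $Cab\,b^*$ and $Cba\,b^*$, and write $\approx$ for $\approx_{\{a,b\}}$. Then
\begin{align*}
\pi(Ca^*b^*)&=\pi(Ca\,a^*b^*)\approx\pi(Ca\,b^*a^*)=\pi(Cab\,b^*a^*)\sim_a\pi(Cba\,b^*a^*)\\
&\approx\pi(Cba\,a^*b^*)=\pi(Cb\,a^*b^*)\approx\pi(Cb\,b^*a^*)=\pi(Cb^*a^*).
\end{align*}
This contradicts the bivalence of $C$.
\end{proof}

\begin{proposition}
\label{prop:prover}
There is a prover, asking only step queries, that wins against every snapshot protocol whose initial configuration is not calm. If $G_\emptyset$ is empty, it wins against every snapshot protocol, and $\cT$ is not solvable 2-concurrently.
\end{proposition}

\begin{proof}
Exploring the solo extensions of a configuration takes finitely many chains. If the configuration is not calm, the prover thereby asks an infinite chain, reaches an illegal configuration, or finds a bivalent one.

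The prover first explores from the initial configuration. Whenever it holds a configuration $C$ that is bivalent for $a,b$, it explores from $Ca$, $Cb$, $Cab$ and $Cba$. By Lemma~\ref{lem:flp}(c), it wins or finds a bivalent proper extension of $C$, to which it commits. If this goes on forever, it also wins.

If $G_\emptyset$ is empty, the initial configuration is never calm, by Lemma~\ref{lem:flp}(a). Every win of this prover exhibits a 2-concurrent execution that is infinite or reaches an illegal configuration.
\end{proof}

\subsection{The adversary}

We return to the setting of Section~\ref{sec:moves}. An answer \textsc{none} is a promise about levels that have not been defined yet. The following lemma will show that later moves, including closings, cannot break it.

\begin{lemma}
\label{lem:none}
Let $\delta$ be defined by moves up to level $t$, and let $C$ be reached without accessing $S_{t+1}$. Suppose that, after some further moves, a schedule of steps by $Q$ from $C$ leads to the outputs $\omega$. Then the same is true after some sequence of idle moves and plantings starting at level $t$.
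\end{lemma}

\begin{proof}
Let $w_1,\dots,w_m$ be the terminated states of level greater than $t$ in the given execution, and let $q_i=\chi(w_i)$. Each set $\alpha_i=H_t(w_i)$ is a view of $S_{t+1}$ in that execution, so we may assume $\alpha_1\subseteq\dots\subseteq\alpha_m$. We claim that
\[
\Lambda_i:=\theta(\alpha_i)\cup\{\lambda(w_1),\dots,\lambda(w_i)\}\in Y(\car\alpha_i).
\]
Among those of $w_1,\dots,w_i$ that have the greatest level, take one with the largest view $\beta$. Let $(W,\mu)$ be the move that terminated it. The labels of the $w_j$ of that level, for $j\le i$, lie in $\mu(\beta)$, and those of lower level lie in $\theta(\beta)$. Also $H_t(\beta)\subseteq\alpha_i$, so $\theta(\alpha_i)\subseteq\theta(\beta)$ by~\eqref{eq:old}, and $\car\beta\subseteq\car\alpha_i$. The claim follows from~\eqref{eq:move}.

Now discard the further moves. Run the given schedule from $C$, omitting all steps on objects beyond $S_t$. This preserves all states of level at most $t$, so we are done if $m=0$. Otherwise, the processes of $\alpha_m$ belong to $Q$, since they updated $S_{t+1}$ in the given schedule. Make one idle move, and schedule them on $S_{t+1}$ so that each $q_i$ obtains the view $\alpha_i$.

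For $i=1,\dots,m$, let $u_i$ be the state of $q_i$ at level $t+i$, and do the following. Plant at $u_i$ a facet containing $\Lambda_i$, with no idle moves and with $W=\{u_i\}$. Then let $q_i,q_{i+1},\dots,q_m$ each update and scan $S_{t+i+1}$, one process after another in this order.

At these levels $q_j$ sees only processes $q_k$ with $k\le j$, so $H_t(u_i)=\alpha_i$. The only terminated states above level $t$ are those created by the earlier plantings, with labels $\lambda(w_1),\dots,\lambda(w_{i-1})$. Hence $\theta(u_i)\subseteq\Lambda_i$ and the planting is allowed. Process $q_i$ gets the view $\{u_i\}$ and terminates with label $\lambda(w_i)$, while the later processes stay active. The final outputs are $\omega$.
\end{proof}

\begin{proposition}
\label{prop:adv}
If $\cT$ has a normal solution, then every prover loses against some NIS protocol.
\end{proposition}

\begin{proof}
An adversary defines $\delta$ by moves while answering the prover. Let $t$ denote the last level defined. Between queries, the last two moves are idle and all states in reached configurations have level less than $t$. The adversary also keeps a \emph{checkpoint} level $c$. It starts with four idle moves and $c=2$, and then follows three rules.
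\begin{enumerate}
\item It answers a step query according to $\delta$. Suppose that this produces a state $v$ of level $t$. It then makes a move with $W=D_t(v)$ which, together with the two preceding idle moves, is a planting at the anchor of $v$. It follows this with two idle moves.
\item On an output query, it checks whether some finite sequence of idle moves and plantings starting at level $t$ yields a suitable schedule. If so, it makes these moves and two more idle moves, and returns the schedule. Otherwise it answers \textsc{none}.
\item When the prover commits to an execution containing a state $v$ of level $c$, it closes around $v$. It then makes four idle moves and sets $c=t-2$.
\end{enumerate}
The moves from level $c$ onward always form a sequence of idle moves and plantings. So Lemma~\ref{lem:close} applies in rule~3.

By Lemma~\ref{lem:safe}, the prover never reaches an illegal configuration. An infinite chain would describe an execution with states of every level, so it would trigger the planting of rule~1 infinitely often. The successive anchors are active states of that execution, and their carriers increase strictly by Lemma~\ref{lem:progress}(b). This is impossible, since a carrier has at most $n$ vertices.

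Similarly, infinitely many phases would commit to an infinite execution. It would reach every checkpoint, and so trigger rule~3 infinitely often. Each anchor after the first is an active state of that execution, at the level defined by the last move of the previous closing. The carriers again increase strictly by Lemma~\ref{lem:progress}(b), which is impossible.

The interaction is therefore finite and the prover loses it. Complete $\delta$ by idle moves. All configurations and schedules returned are correct for this protocol, and all answers \textsc{none} are correct by Lemma~\ref{lem:none}.
\end{proof}

\subsection{Applications}

\paragraph{Decidability, queries and reductions.}
The following consequences hold for all tasks.

\begin{corollary}
\textup{(a)} It is decidable whether a task has an extension-based proof.

\textup{(b)} A task that has an extension-based proof with output or assignment queries has one without them.

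\textup{(c)} Suppose that $\cT$ is wait-free solvable from registers and any number of instances of a task $\mathcal S$. If $\cT$ has an extension-based proof, then so does $\mathcal S$.
\end{corollary}

\begin{proof}
Definition~\ref{def:profile} computes $G_\emptyset$ in finitely many steps, which gives (a). Part (b) is the implication from (i) to (ii) in Theorem~\ref{thm:main}. For (c), if $\mathcal S$ has no extension-based proof, then it is solvable with registers and 2-set agreement objects. Substituting this solution for each instance of $\mathcal S$ solves $\cT$ with the same objects.
\end{proof}

\paragraph{Renaming and weak symmetry breaking.}
In these tasks the inputs are distinct identifiers from a finite ordered set. In \emph{$M$-renaming}, the processes must output distinct names in $\{1,\dots,M\}$. In \emph{weak symmetry breaking}, they output bits, which must not all be equal if all $n$ processes output.

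For input simplexes $\sigma,\sigma'$ of the same size, consider the bijection $\sigma\to\sigma'$ that preserves the order of identifiers. It turns each state with carrier $\sigma$ into a state with carrier $\sigma'$, called a \emph{copy}. An NIS protocol is \emph{comparison-based} if $\delta$ treats all copies of a state alike. These tasks are posed for comparison-based protocols, so the prover only has to defeat those, and the adversary must produce one.

\begin{theorem}
Against comparison-based NIS protocols, $M$-renaming has an extension-based proof if and only if $M\le n$. Weak symmetry breaking has none for $n\ge3$.
\end{theorem}

\begin{proof}
Let $M\le n$. By Proposition~\ref{prop:prover}, it suffices to show that the initial configuration is not calm. Suppose that it is. Then it yields a profile by Lemma~\ref{lem:flp}(a), which forces $M=n$. Over a facet of $\cI$, each $\sim_a$ preserves all outputs, since $n-1$ names determine the last. By~\eqref{eq:square} and~\eqref{eq:mono}, when all $n$ processes run one after another, exchanging two consecutive ones does not change the outputs. Any process can run first, so each outputs its solo name. These names are equal in a comparison-based protocol, a contradiction.

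In the remaining cases, $Y(\sigma)=\Delta(\sigma)$ is a normal solution. Conditions (N1) and (N2) are immediate. For renaming with $M>n$, we go from a facet $y$ to a facet $y'$ by giving the processes their names in $y'$ one at a time. If a name is held by another process, we first move that process to a free name. No vertex of $y\cap y'$ is moved, so (N3) holds. For weak symmetry breaking, the facets containing a given simplex form a cube graph with at most one vertex removed, or the $n$-cube with two antipodal vertices removed. These graphs are connected when $n\ge3$.

It remains to make the adversary comparison-based. In each non-idle move that it makes, all vertices of $W$ have the same carrier. We enlarge $W$ by all their copies, and give copies the same output value. Adjacent states of the same positive level have nested carriers, so a simplex meets at most one copy of $W$. By~\eqref{eq:old} and~\eqref{eq:new}, the terminated states contributing to $\theta(\beta)$ have carriers inside $\car\beta$. So, by induction on the level, $\theta$ commutes with copying, the enlarged move satisfies~\eqref{eq:move}, and $\delta$ is comparison-based.

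Lemmas~\ref{lem:safe} and~\ref{lem:progress} apply as stated. In Lemma~\ref{lem:close}, at most one copy of $z'$ lies in $D_s$, and the vertices of $D_{s'}$ have heard no other. So the chart is extended as before. In Lemma~\ref{lem:none}, for $j<i$ the state $u_i$ has heard $u_j$, and hence no other copy of $u_j$. By~\eqref{eq:old} and~\eqref{eq:new}, the other copies add nothing to $\theta(u_i)$, and they terminate no state of the schedule constructed there. The proof of Proposition~\ref{prop:adv} now applies unchanged.
\end{proof}

So $n+1$ names, the lower bound of~\cite{ABDPR}, is the best that an extension-based proof can give. Topological arguments give $2n-1$ when $n$ is a prime power~\cite{CR}.

\section{Conclusions}

For finite tasks, extension-based proofs establish exactly the impossibility results that survive the addition of 2-set agreement objects. Whenever such a proof exists, a single valency argument supplies one, and it never runs more than two processes at once.

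Several questions remain. We have not determined the complexity of deciding whether $G_\emptyset$ is empty. Lemma~\ref{lem:none} uses the freedom to schedule arbitrary nested views, so the immediate snapshot version of the game needs a separate argument. It would also be interesting to find a natural strengthening of the prover that corresponds in the same way to $k$-set agreement for each $k>2$.

\end{document}
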